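\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Singularity Analysis Through Coefficient Positivity:\\
Convergence of Stokes's Expansion for Deep-Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

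\begin{document}
\maketitle

\begin{abstract}
We determine where and how Stokes's 1880 expansion for periodic gravity waves
on deep water stops converging. Schwartz found numerically in 1974 that the
expansion is halted by a square-root branch point before it reaches the highest
wave, and we prove that this is so. A change of variable turns the wave problem
into a fixed-point equation with non-negative coefficients, from which we
deduce that every coefficient of the expansion is positive. A spectral estimate
then shows that the wave at the edge of the disk of convergence is still
analytic. The first Fourier coefficient has a non-degenerate local maximum at
this wave, and singularity analysis gives the asymptotics of the coefficients.
\end{abstract}

\section{Introduction}

A Stokes wave is a periodic wave that travels without changing shape on the
surface of an ideal irrotational fluid. We take the depth to be infinite, the
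acceleration of gravity to be $1$ and the wavelength to be $2\pi$. Following
Stokes~\cite{Stokes}, describe the fluid as the image of the lower half-plane
under a conformal map $\xi\mapsto\xi+i\sum_{n\ge1}a_ne^{-in\xi}$ with real
coefficients $a_n$. The free surface is then the curve
\[
 x(t)=t+\sum_{n\ge1}a_n\sin nt,\qquad y(t)=\sum_{n\ge1}a_n\cos nt .
\]
If $c$ is the speed of the wave, Bernoulli's law says that for some
constant~$K$,
\begin{equation}\label{eq:bernoulli}
 \bigl(K-2y(t)\bigr)\,\bigl|W(e^{it})\bigr|^2=c^2,
 \qquad\text{where}\quad W(\zeta)=1+\sum_{n\ge1}na_n\zeta^n .
\end{equation}
We call a solution a \emph{regular wave} if $c>0$, the $a_n$ decay
exponentially, and $\Re W>0$ on the closed unit disk. The map above is then
injective, the surface is an analytic graph, and the flow has no stagnation
point. The \emph{height} of the wave is $y(0)-y(\pi)=2(a_1+a_3+\cdots)$.

\emph{Stokes's expansion} is the formal solution of~\eqref{eq:bernoulli} in
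which
\[
 a_1=\eps,\qquad a_n=\eps^n\alpha_n(s),\qquad s=\eps^2,
\]
and $\alpha_n$, $K$ and $c^2$ are power series in $s$. It begins
\[
 a_2=\eps^2+\tfrac12\eps^4+\tfrac{29}{12}\eps^6+\cdots,\qquad
 a_3=\tfrac32\eps^3+\tfrac{19}{12}\eps^5+\cdots,\qquad
 c^2=1+\eps^2+\tfrac72\eps^4+\tfrac{229}{12}\eps^6+\cdots.
\]
Nekrasov~\cite{Nekrasov} and Levi-Civita~\cite{LeviCivita} justified such
expansions at small amplitude. This left the question of how far the series
converges, and in particular whether it reaches the highest wave, which has a
stagnation point at a corner of $120^\circ$. Schwartz~\cite{Schwartz} computed
the series to high order and concluded, from the behaviour of the computed
terms, that it does not. We record the deep-water case of his finding as a
conjecture.

\begin{conjecture}[after Schwartz~\cite{Schwartz}]\label{conj:schwartz}
The convergence of Stokes's expansion is limited by a square-root branch
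point, which corresponds to a wave lower than the highest one.
\end{conjecture}

We prove this conjecture. The first step is to show that the positive signs
visible above persist to all orders.

\begin{theorem}\label{thm:positive}
Every coefficient of the power series $K(s)$, $c^2(s)$ and $\alpha_n(s)$,
$n\ge2$, is positive.
\end{theorem}

\begin{theorem}\label{thm:main}
There is a number $\rho\in[1/5,1/e]$ with the following properties.
\begin{enumerate}[(i)]
\item For $0<\eps\le\rho$, Stokes's expansion converges to a regular wave.
\item Each series $f$ in Theorem~\ref{thm:positive} has radius of convergence
$\rho^2$, and $s=\rho^2$ is its only singularity on the circle of convergence.
There is a constant $C_f>0$ such that
\[
 f(s)=f(\rho^2)-C_f\sqrt{1-s/\rho^2}+O(1-s/\rho^2)
 \quad\text{as } s\to\rho^2,
\]
and the coefficients of $f$ satisfy
\[
 [s^m]f(s)\sim\frac{C_f}{2\sqrt\pi}\,m^{-3/2}\rho^{-2m}
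 \quad\text{as } m\to\infty .
\]
\item There is a real-analytic curve of regular waves, with parameter $\tau$
near $0$, which is given by Stokes's expansion for $\tau\le0$. At $\tau=0$ the
coefficient $a_1$ has a non-degenerate local maximum, equal to $\rho$, while
the height and the speed have positive derivatives.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:positive}, the height and speed given by the expansion
increase with $\eps$. Part~(iii) therefore has the following consequence.

\begin{corollary}
Conjecture~\ref{conj:schwartz} holds. In fact there are regular waves that are
higher and faster than every wave to which Stokes's expansion converges.
\end{corollary}

The proof takes the generating function of the $\alpha_n$ as a new independent
variable. The wave problem then becomes an infinite system of equations with
non-negative coefficients. Finite systems of this kind have square-root
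singularities, by the Drmota--Lalley--Woods
theorem~\cite[Sect.~VII.6]{FlajoletSedgewick}, and we follow the outline of that
theorem (see~\cite{DGM} for infinite systems). The obstacle is that our system
degenerates at a stagnation point, so we must show that no stagnation point
forms while the series converges. No step relies on machine computation.

\subsection{A Short History of the Expansion}

Burnside~\cite{Burnside} questioned the convergence of Stokes's series shortly
after Wilton~\cite{Wilton} had extended it by hand. The proofs of Nekrasov and
Levi-Civita were followed by Struik's in finite depth~\cite{Struik}, and Berti,
Maspero and Ventura~\cite{BMV} have more recently proved convergence in spaces
of analytic functions. These results concern small amplitudes and do not
identify the singularity that limits convergence. Since Schwartz's work,
high-order computations have generally used other expansion parameters; see for
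instance Cokelet~\cite{Cokelet}.

Waves of large amplitude have been constructed by different means. Keady and
Norbury~\cite{KeadyNorbury} obtained a global continuum of waves, Amick,
Fraenkel and Toland~\cite{AFT} established the corner of the limiting wave, and
Buffoni, Dancer and Toland~\cite{BDT} obtained a global curve by analytic
bifurcation theory. The survey~\cite{Survey} describes this literature. The
closest positivity result that we know is due to Plotnikov and
Toland~\cite{PlotnikovToland}, who showed that the Fourier coefficients of the
angle of the surface form a positive log-convex sequence. That statement is
about the values of the coefficients at a given wave, whereas
Theorem~\ref{thm:positive} is about their Taylor expansions in the amplitude.

Our exclusion of stagnation uses an idea of Plotnikov~\cite{Plotnikov},
developed for periodic waves in~\cite{BDT} and made quantitative by
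Shargorodsky~\cite{Shargorodsky}: waves of bounded Morse index stay away from
stagnation. What we add is that coefficient positivity bounds the Morse index
throughout the interval of convergence. We include a proof of the form of
Plotnikov's principle that we need.

\section{A Change of Variable and Coefficient Positivity}

Put $b_0=1$ and $b_n=na_n$, so that $W=\sum_{n\ge0}b_n\zeta^n$. On the circle
$\zeta=e^{it}$ we write $P=K-2y=K-\sum_{n\ge1}a_n(\zeta^n+\zeta^{-n})$ and
$\overline W=W(1/\zeta)$. For $n\ge1$ the coefficient of $\zeta^n$ in $PW$ is
\begin{equation}\label{eq:E}
 E_n=Kb_n-\sum_{k=1}^n a_kb_{n-k}-\sum_{j\ge1}a_jb_{n+j}.
\end{equation}
The following quadratic form of the problem is due to
Longuet-Higgins~\cite{LH}.

\begin{lemma}\label{lem:LH}
For formal expansions, equation~\eqref{eq:bernoulli} is equivalent to
\begin{equation}\label{eq:LH}
 E_n=0\quad(n\ge1),\qquad c^2=K-\sum_{j\ge1}a_jb_j .
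\end{equation}
For real sequences with $\sum|b_n|<\infty$, the equations~\eqref{eq:LH}
imply~\eqref{eq:bernoulli}.
\end{lemma}

\begin{proof}
If~\eqref{eq:bernoulli} holds formally, then $PW=c^2/\overline W$ contains no
positive power of $\zeta$ and has constant term $c^2$. This is~\eqref{eq:LH}.
Conversely, \eqref{eq:LH} implies that $PW\overline W$ contains no positive
power of $\zeta$ and has constant term $c^2$. As it is invariant under
$\zeta\mapsto1/\zeta$, it equals $c^2$.
\end{proof}

Let $\beta_0=1$ and $\beta_n=n\alpha_n$, where $\alpha_1=1$. Then
$E_n=\eps^ne_n$ with
\[
 e_n=K\beta_n-\sum_{k=1}^n\alpha_k\beta_{n-k}
     -\sum_{j\ge1}s^j\alpha_j\beta_{n+j}.
\]
The equation $e_1=0$ and the formula for $c^2$ become
\begin{equation}\label{eq:Kc}
 K=1+\sum_{j\ge1}s^j\alpha_j\beta_{j+1},\qquad
 c^2=1+\sum_{j\ge1}s^j\alpha_j(\beta_{j+1}-\beta_j).
\end{equation}
For $n\ge2$, the coefficient of $s^m$ in $e_n=0$ expresses
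$(n-1)[s^m]\alpha_n$ through coefficients of lower order in $s$ and the
$[s^m]\alpha_k$ with $k<n$. Hence Stokes's expansion exists and is unique.
This recurrence has terms of both signs, because $K$ multiplies $\beta_n$, and
our aim is to remove them.

Let $G(w)=\sum_{k\ge1}g_kw^k$ have indeterminate coefficients. Define a series
$\phi$ and a linear operator $T$ on power series in $w$ by
\begin{equation}\label{eq:T}
 \phi=\exp\Bigl(w+\sum_{k\ge1}\frac{g_k}{k}w^k\Bigr),\qquad
 TF=\frac{\phi F-(1-w-G)F(0)}{w}.
\end{equation}
Set $R_j=T^j1$ and
\begin{equation}\label{eq:Psi}
 \Psi(s,G)=\sum_{j\ge1}\frac{s^j}{j}\,R_{j-1}(0)\,\bigl(R_j-R_j(0)\bigr).
\end{equation}

\begin{proposition}\label{prop:key}
Let $A(z)=\sum_{n\ge1}\alpha_nz^n$ be the solution of $A=z\phi(A)$. Put
$\beta_n=n\alpha_n$ and define $K$ by~\eqref{eq:Kc}. Then
$R_j(0)=\beta_{j+1}$ for all $j\ge0$, and
\begin{equation}\label{eq:key}
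 \sum_{n\ge1}e_nz^n=zA'(z)\,\bigl(G-\Psi(s,G)\bigr)\big|_{w=A(z)} .
\end{equation}
\end{proposition}

\begin{proof}
The inverse of $A$ is $w/\phi(w)$, whose derivative is $(1-w-G)/\phi$. Thus
\begin{equation}\label{eq:ode}
 A'\cdot\bigl(1-A-G(A)\bigr)=\phi(A)=A/z .
\end{equation}
For any series $F$ it follows that
\[
 A'\cdot(TF)(A)=\frac{\phi(A)}{A}\bigl(A'F(A)-F(0)\bigr)
 =\frac{A'F(A)-F(0)}{z}.
\]
In other words, $T$ shifts the coefficients of $A'F(A)$ by one place. Starting
from $F=1$ we obtain $zA'R_j(A)=\sum_{n\ge1}\beta_{n+j}z^n$, and in particular
$R_j(0)=\beta_{j+1}$. Equation~\eqref{eq:ode} also gives
$A\cdot(1+zA')=zA'\cdot(1-G(A))$. Therefore
\[
 \sum_{n\ge1}e_nz^n
 =zA'\cdot\Bigl(K-1+G(A)-\sum_{j\ge1}s^j\alpha_jR_j(A)\Bigr).
\]
Since $K-1=\sum_js^j\alpha_jR_j(0)$ and $\alpha_j=R_{j-1}(0)/j$, this
is~\eqref{eq:key}.
\end{proof}

We write $F_1\succeq F_2$ when $F_1-F_2$ has non-negative coefficients in all
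variables present, including the $g_k$.

\begin{lemma}\label{lem:signs}
We have $R_j\succeq0$ and $\Psi\succeq0$. Moreover,
\begin{equation}\label{eq:signs}
 \beta_2=2(1+g_1),\qquad \beta_{j+1}\succeq\beta_2\beta_j\quad(j\ge1),\qquad
 [w]\Psi\succeq\tfrac s2(1+g_1)^2,
\end{equation}
and for all $i,k\ge1$ the monomial $s^{k+1}g_kw^i$ has a positive coefficient
in $\Psi$.
\end{lemma}

\begin{proof}
Rewrite the definition of $T$ as
\begin{equation}\label{eq:Tpos}
 TF=\phi\cdot\frac{F-F(0)}{w}+F(0)R_1,\qquad R_1=\frac{(\phi-1)+w+G}{w}.
\end{equation}
This shows that $R_j\succeq R_{j-1}(0)R_1\succeq0$. The
relations~\eqref{eq:signs} follow, using $R_1(0)=2(1+g_1)$ and
$[w]R_1=\frac12(1+g_1)^2+\frac32g_2$. It also shows that every coefficient
$[w^i]R_j$ with $j\ge1$ has a positive constant term, because
$R_1\succeq(e^w-1)/w$. Finally, Lagrange inversion gives
$\alpha_{k+1}=\frac1{k+1}[w^k]\phi^{k+1}\succeq g_k/k$, so the term $j=k+1$
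of~\eqref{eq:Psi} contains $s^{k+1}g_kw^i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Each coefficient $[s^jw^i]\Psi$ is a polynomial in the $g_k$, and $s$ divides
$\Psi$. Iterating $\Psi$ from $G=0$ therefore converges, order by order in $s$,
to a series $G(s)\succeq0$ satisfying
\begin{equation}\label{eq:fix}
 G(s)=\Psi(s,G(s)).
\end{equation}
By Proposition~\ref{prop:key} and uniqueness, the corresponding $\alpha_n$ are
those of Stokes's expansion. From~\eqref{eq:signs} we get
$g_1(s)\succeq s/2+sg_1(s)$, so all coefficients of $\beta_2=2(1+g_1(s))$ are
positive. Combining \eqref{eq:signs} with~\eqref{eq:Kc} gives
$\beta_n\succeq\beta_2^{n-1}$ and $K\succeq c^2\succeq1+s(\beta_2-1)$, which
proves the theorem.
\end{proof}

\begin{example}
At $G=0$ we have $A=ze^A$, so that $\beta_n(0)=n^n/n!$. In this case
$R_1=2+\frac12w+\frac16w^2+\cdots$ and $R_2=\frac92+\frac53w+\cdots$. One
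iteration gives $G(s)=s(\frac12w+\frac16w^2+\cdots)+O(s^2)$, and a second gives
$g_1(s)=\frac12s+(\frac34+\frac53)s^2+\cdots$. Since $\alpha_2=1+g_1$, we
recover the classical coefficients $\frac12$ and $\frac{29}{12}$ of $a_2$.
\end{example}

\section{The Dominant Singularity}

Let $\rho^2$ be the radius of convergence of $K(s)$. For $\eps>0$ we evaluate
series with non-negative coefficients in $[0,\infty]$, where they may be
rearranged freely, and we put
\[
 h=\sum_{n\ge1}a_n,\qquad q=\sum_{n\ge1}b_n .
\]

\begin{definition}
A number $\eps>0$ is \emph{admissible} if $K(\eps^2)<\infty$ and
$\sum_na_n(\eps)\lambda^n<\infty$ for some $\lambda>1$.
\end{definition}

Theorem~\ref{thm:main} rests on three propositions.

\begin{proposition}\label{prop:inside}
We have $1/5\le\rho\le1/e$, and every $\eps\in(0,\rho)$ is admissible. At each
admissible $\eps$ the expansion converges to a regular wave, and
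$1\le c^2\le K<2$.
\end{proposition}

\begin{proposition}\label{prop:edge}
The number $\rho$ is itself admissible.
\end{proposition}

\begin{proposition}\label{prop:fold}
Each series in Theorem~\ref{thm:positive} continues analytically across every
point $s\ne\rho^2$ of the circle $|s|=\rho^2$. Near $\rho^2$ it is a convergent
power series in $\sqrt{1-s/\rho^2}$ with negative linear coefficient.
Furthermore, Theorem~\ref{thm:main}(iii) holds.
\end{proposition}

These are proved in Sections~\ref{sec:sum}, \ref{sec:crest} and~\ref{sec:fold}
respectively. The last two use a study of the linearization of~\eqref{eq:fix},
carried out in Section~\ref{sec:linear}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:inside} and~\ref{prop:edge} give the bounds on $\rho$
and part~(i). Proposition~\ref{prop:fold} gives part~(iii) and the singular
expansion in part~(ii). It also shows that $f$ is analytic in a disk of radius
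larger than $\rho^2$, slit along $[\rho^2,\infty)$. The transfer theorem of
Flajolet and Odlyzko~\cite{FlajoletOdlyzko} then yields the asymptotics of
$[s^m]f$.
\end{proof}

\subsection{Summing the Series}\label{sec:sum}

For $r>0$ let $\mA_r$ be the Banach algebra of series $F=\sum f_kw^k$ with
$\|F\|=\sum|f_k|r^k<\infty$, and let $\mA_r^0$ be the subspace where $f_0=0$.
For $G\in\mA_r^0$ put
\[
 \kappa(G)=\frac1r\exp\Bigl(r+\sum_{k\ge1}\frac{|g_k|}{k}r^k\Bigr)
 \ge\frac{\|\phi\|}{r}.
\]
If $r+\|G\|\le1$, then \eqref{eq:Tpos} gives $\|R_1\|\le\|\phi\|/r$ and hence
$\|T\|\le\kappa$. Consequently
\begin{equation}\label{eq:norms}
 |\beta_{j+1}|\le\|R_j\|\le\kappa^j,\qquad
 \|\Psi(s,G)\|\le\sum_{j\ge1}\frac{|s|^j\kappa^{2j-1}}{j}.
\end{equation}
Thus $\Psi$, $K$, $c^2$ and the $\alpha_n$ are holomorphic functions of $(s,G)$
on the open set
\[
 \mU_r=\bigl\{(s,G)\in\mathbb C\times\mA_r^0:\
 r+\|G\|<1,\ |s|\,\kappa(G)^2<1\bigr\}.
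\]
On this set the identity~\eqref{eq:key} holds coefficientwise in $z$.

\begin{lemma}\label{lem:space}
Let $\eps$ be admissible, and let $h$ be evaluated at $\eps$. There is an
$r\ge h$ such that $(s,G(s))\in\mU_r$ and $\kappa(G(s))<1/\eps$ whenever
$|s|\le\eps^2$. The map $s\mapsto G(s)\in\mA_r^0$ is continuous on this closed
disk, is holomorphic inside it, and satisfies~\eqref{eq:fix}.
\end{lemma}

\begin{proof}
Take $s=\eps^2$. Choose $z_1>\eps$ inside the disk of convergence of $A(z)$ and
set $r=A(z_1)\ge A(\eps)=h$. Equation~\eqref{eq:ode} can be written
\[
 zA'=A+zA'\cdot\bigl(A+G(A)\bigr),
\]
an identity between series in $s$ and $z$ with non-negative coefficients. Its
left side is finite at $z_1$, so $r+\|G(\eps^2)\|<1$. Evaluating $A=z\phi(A)$
at $z_1$ gives $\kappa(G(\eps^2))=1/z_1<1/\eps$. The remaining assertions
follow because $G(s)\succeq0$, so that its series in $s$ converges absolutely
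in $\mA_r^0$ for $|s|\le\eps^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inside}]
Take $r=0.7$ and $s=1/25$. If $\|G\|\le0.3$, then $\kappa\le e/0.7<3.9$, and
\eqref{eq:norms} gives
\[
 \|\Psi(s,G)\|\le\frac1{3.9}\log\frac1{1-3.9^2/25}<0.3 .
\]
All iterates of $\Psi$ starting from $0$ therefore have norm at most $0.3$.
They increase coefficientwise to $G(s)$, so $\|G(1/25)\|\le0.3$. Now
\eqref{eq:Kc} and~\eqref{eq:norms} show that $K(1/25)<\infty$, whence
$\rho\ge1/5$.

If $\eps<\eps'<\rho$, then $\sum_jja_j(\eps')^2\le K(\eps'^2)<\infty$
by~\eqref{eq:LH}. Positivity gives $a_n(\eps)\le(\eps/\eps')^na_n(\eps')$, so
$\eps$ is admissible.

Now let $\eps$ be any admissible number. The equations~\eqref{eq:LH} hold for
the sums, so \eqref{eq:bernoulli} holds by Lemma~\ref{lem:LH}, with
$1\le c^2\le K$. Putting $z=\eps\zeta$ in~\eqref{eq:ode} yields
\begin{equation}\label{eq:W}
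 W(\zeta)=1+zA'(z)=\frac{1-G(A)}{1-A-G(A)} .
\end{equation}
For $|\zeta|\le1$ we have $|A|+|G(A)|<1$ by Lemma~\ref{lem:space}. Hence
$|1-1/W|<1$, that is, $\Re W>1/2$, and the wave is regular.

Finally, \eqref{eq:norms} and $\kappa<1/\eps$ give $b_n\le\eps$ for $n\ge1$.
Since $b_n\ge\eps^nn^n/n!$, we must have $\eps\le1/e$, so $\rho\le1/e$.
Moreover $K=1+\eps^{-1}\sum_ja_jb_{j+1}\le1+h$, while \eqref{eq:bernoulli} at
$t=0$ reads
\begin{equation}\label{eq:crest}
 K-2h=\frac{c^2}{(1+q)^2}>0 .
\end{equation}
Thus $h<1$ and $K<2$.
\end{proof}

\subsection{The Linearized Fixed-Point Equation}\label{sec:linear}

Fix an admissible $\eps$ and the space $\mA_r^0$ of Lemma~\ref{lem:space}. For
$|s|\le\eps^2$ let $M(s)=D_G\Psi(s,G(s))$. By Lemma~\ref{lem:signs}, each entry
$M_{ik}(s)$ of its matrix in the basis $(w^k)_{k\ge1}$ is a non-zero power
series in $s$ with non-negative coefficients. In particular, all entries are
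positive when $s>0$.

\begin{lemma}\label{lem:compact}
The operator $M(s)$ is the sum of a compact operator and an operator of norm
at most $1-(K-2h)q/h<1$, where $K$, $h$ and $q$ are evaluated at $\eps$.
\end{lemma}

\begin{proof}
Let a dot denote the derivative with respect to $G$ in the direction
$\gamma=\sum\gamma_kw^k$. Then $\dot\phi=\phi\,J\gamma$, where
$J\gamma=\sum\gamma_kw^k/k$ defines a compact operator. From~\eqref{eq:T},
\[
 \dot TF=\frac{F\phi\,J\gamma+F(0)\gamma}{w},\qquad
 \dot R_j=\sum_{i=1}^jT^{j-i}\,\dot T R_{i-1}.
\]
We may differentiate~\eqref{eq:Psi} term by term, with convergence in operator
norm. The terms containing $J$ are compact, and those in which the scalar
$R_{j-1}(0)$ is differentiated have rank one. What remains is the operator
\[
 \gamma\longmapsto\sum_{j\ge1}s^j\alpha_j\sum_{i=1}^j\beta_i\,T^{j-i}(\gamma/w),
\]
followed by removal of the constant term. Since $\|T\|\le1/\eps$ and $r\ge h$,
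its norm is at most $h^{-1}\sum_{1\le i\le j}a_jb_i$. Summing the equations
$E_n=0$ over $n\ge1$ gives
\[
 Kq=h(1+q)+hq-\sum_{1\le i\le j}a_jb_i .
\]
The bound follows, and it is less than $1$ by~\eqref{eq:crest}.
\end{proof}

It follows that $I-M(s)$ is Fredholm of index zero, and that every spectral
value of $M(s)$ of modulus at least $1$ is an isolated pole of the resolvent.
We can therefore use the Perron--Frobenius argument.

\begin{lemma}\label{lem:perron}
Let $0<s\le\eps^2$, and let $\mu$ be the spectral radius of $M=M(s)$.
\begin{enumerate}[(i)]
\item If $\mu\ge1$, there are $p\in\mA_r^0$ and a bounded functional $\ell$,
both with all coordinates positive, such that $Mp=\mu p$ and $\ell M=\mu\ell$.
\item If $s<\eps^2$, then $\mu<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spectral radius of a positive operator on a Banach lattice belongs to its
spectrum. So if $\mu\ge1$, then $\mu$ is a pole of the resolvent, say of order
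$d$. The operator $\lim_{x\downarrow\mu}(x-\mu)^d(xI-M)^{-1}$ is non-zero and
has non-negative entries. A non-zero column and a non-zero row of it give $p$
and $\ell$. Their coordinates are positive because the entries of $M$ are.

For $s<\eps^2$, differentiating~\eqref{eq:fix} with respect to $s$ gives
$\partial_sG=M\,\partial_sG+\partial_s\Psi$. If $\mu\ge1$, then
$(1-\mu)\,\ell(\partial_sG)=\ell(\partial_s\Psi)>0$. This is impossible, as
$\partial_sG$ has non-negative coordinates.
\end{proof}

\subsection{Keeping the Crest Away from Stagnation}\label{sec:crest}

By~\eqref{eq:crest}, we have to bound $q$ as $\eps$ increases to $\rho$. Let
$0<\eps<\rho$. The Jacobian of~\eqref{eq:E} with respect to $(a_n)$, at
fixed~$K$, is the symmetric matrix
\[
 L_{nm}=(nK-1)\delta_{nm}-\max(n,m)\,a_{|n-m|}-(n+m)\,a_{n+m}
 \qquad(n,m\ge1),
\]
where $a_0=0$.

\begin{lemma}\label{lem:injective}
If $u=(u_n)_{n\ge1}$ is a rapidly decreasing real sequence and $Lu=0$, then
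$u=0$.
\end{lemma}

\begin{proof}
Write $b=(b_n)_{n\ge1}$. Differentiating $E_n=0$ with respect to $\eps$ gives
$L\,\partial_\eps a+(\partial_\eps K)b=0$, where $\partial_\eps K>0$ and
$\partial_\eps a$ decays exponentially. As $L$ is symmetric, $u\cdot b=0$.

Apply Section~\ref{sec:linear} to an admissible number larger than $\eps$, and
put $s=\eps^2$. By Lemma~\ref{lem:perron}(ii), $I-M(s)$ is invertible. Given
$n\ge2$, we can therefore solve
\[
 (I-M(s))\gamma=F_n,\qquad\text{where}\quad
 F_n=\Bigl(\frac w\phi\Bigr)^{n-1}\frac{1-w-G}{\phi}\in\mA_r^0 .
\]
By~\eqref{eq:ode}, $zA'F_n(A)=z^n$. Differentiate~\eqref{eq:key} at $G=G(s)$ in
the direction $\gamma$. Since $G-\Psi$ vanishes there, we obtain
$\dot e_m=\delta_{mn}$ for all $m\ge1$. In terms of $a_j=\eps^j\alpha_j$ this
says that $(L\dot a+\dot Kb)_m=\eps^n\delta_{mn}$. The sequence $\dot a$ decays
exponentially, by~\eqref{eq:norms} and Cauchy's estimate. Pairing with $u$
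gives $u_n=0$. This holds for all $n\ge2$, and $u\cdot b=0$ then forces
$u_1=0$.
\end{proof}

Write $\av{\,\cdot\,}$ for the mean over the unit circle, and let
$D=\zeta\,d/d\zeta=-i\,d/dt$. Let $\Lambda$ be the operator with
$\Lambda e^{int}=|n|e^{int}$, so that
\begin{equation}\label{eq:Lambda}
 \Lambda f(t)=\frac1{4\pi}\,\mathrm{p.v.}\!\int_0^{2\pi}
 \frac{f(t)-f(t')}{\sin^2\frac{t-t'}2}\,dt',\qquad
 \Re W=1-\tfrac12\Lambda P .
\end{equation}
The next lemma is a version of Plotnikov's
transformation~\cite{Plotnikov,BDT}. The positivity that it asserts is the
Taylor sign condition, and our argument for it follows Wu~\cite{Wu}.

\begin{lemma}\label{lem:plotnikov}
On the unit circle, the function $\Omega=|W|^2W-c^2\,DW/W$ is real, even in $t$
and positive. If $V=\sum_{n\ge1}v_n\zeta^n$ has rapidly decreasing real
coefficients, $v=\Re V$, and $U=WV=\sum_{n\ge1}u_n\zeta^n$, then
\begin{equation}\label{eq:Q}
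 u\cdot Lu=2Q(v),\qquad\text{where}\quad
 Q(v)=c^2\av{v\Lambda v}-\av{\Omega v^2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $DP=-2i\Im W$. On the other hand, $P=c^2/|W|^2$ gives
$DP/P=-2i\Im(DW/W)$. Hence $\Omega$ is real, and it is even because the $b_n$
are real. With $X=1/W$ we have $P=c^2|X|^2$ and $DX=\Lambda X$, so
by~\eqref{eq:Lambda}
\[
 \frac{\Omega}{|W|^2}=\Re W+c^2\Re(\overline X\Lambda X)
 =1+\frac{c^2}{8\pi}\int_0^{2\pi}
   \frac{|X(t)-X(t')|^2}{\sin^2\frac{t-t'}2}\,dt'\ge1 .
\]
Next, the identity $\max(n,m)=\frac12(n+m)+\frac12|n-m|$ shows that
\[
 u\cdot Lu=\av{P\,\overline U\,DU}-\av{|U|^2\Re W}-\av{\overline WU^2}.
\]
Substitute $U=WV$. Then $P\overline U\,DU=c^2(\overline V\,DV+|V|^2DW/W)$ and
$\overline WU^2=(\Omega+c^2DW/W)V^2$. The function $V^2DW/W$ is holomorphic in
the disk and vanishes at $0$, so it has mean zero. Taking real parts leaves
\[
 u\cdot Lu=c^2\sum_{n\ge1}nv_n^2-\av{\Omega\,(|V|^2+\Re V^2)}=2Q(v).\qedhere
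\]
\end{proof}

We now use an inequality of Hersch, Payne and Schiffer~\cite{HPS}. If $m$ is a
smooth positive function on the unit circle and
$0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ are the eigenvalues of the Steklov
problem $\Lambda v=\sigma mv$, then $\sigma_k\av m\le k$ for every $k$.

\begin{lemma}\label{lem:mean}
For $0<\eps<\rho$ we have $\av\Omega<4c^2$.
\end{lemma}

\begin{proof}
Let $\mH$ be the Hilbert space of real even functions of mean zero with squared
norm $\av{v\Lambda v}$. The quadratic form $c^{-2}\av{\Omega v^2}$ defines a
compact non-negative self-adjoint operator on $\mH$, which depends continuously
on $\eps\in[0,\rho)$. At $\eps=0$ its eigenvalues are
$1,\frac12,\frac13,\dots$.

For $\eps>0$ the number $1$ is not an eigenvalue. Indeed, an eigenfunction
would satisfy $c^2\Lambda v=\Omega v-\av{\Omega v}$ and hence be smooth. The
map $V\mapsto WV$ is a bijection on the series allowed in
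Lemma~\ref{lem:plotnikov}, so polarizing~\eqref{eq:Q} would give $Lu=0$,
contrary to Lemma~\ref{lem:injective}. By continuity, the second largest
eigenvalue stays below $1$ for all $\eps<\rho$. A subspace of $\mH$ on which
$Q\le0$ thus has dimension at most one. Dropping the condition on the mean, a
space of even functions on which $Q\le0$ has dimension at most two.

The same bound holds for smooth odd functions. If $v$ is odd, put
$\tilde v(t)=v(|t|)$ for $|t|\le\pi$. Reflecting the harmonic extension of $v$
evenly across the real diameter gives an extension of $\tilde v$ with the same
Dirichlet integral. Hence $Q(\tilde v)\le Q(v)$, and $v\mapsto\tilde v$ is
linear and injective.

The Steklov problem with weight $m=\Omega/c^2$ has a basis of even and odd
eigenfunctions. We have shown that at most four of its eigenvalues are at most
$1$. So $\sigma_4>1$, and $\av m\le4/\sigma_4<4$.
\end{proof}

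\begin{lemma}\label{lem:q}
The quantity $q$ is bounded uniformly for $0<\eps<\rho$.
\end{lemma}

\begin{proof}
Write $\log W=\sum_{n\ge1}l_n\zeta^n$, so that
$\log P=\log c^2-2\sum_nl_n\cos nt$. Since $\av{DW/W}=0$, we have
$\av\Omega/c^2=\av{\Re W/P}$. Using~\eqref{eq:Lambda} and the elementary
inequality $(x-x')^2/(xx')\ge(\log x-\log x')^2$ for $x,x'>0$, we find
\[
 4>\Bigl\langle\frac{\Re W}{P}\Bigr\rangle
 \ge-\frac12\Bigl\langle\frac{\Lambda P}{P}\Bigr\rangle
 \ge\frac12\av{\log P\;\Lambda\log P}=\sum_{n\ge1}nl_n^2 .
\]
The first Lebedev--Milin inequality~\cite[Ch.~5]{Duren} states that
$\av{|e^f|^2}\le\exp\sum_n n|f_n|^2$ for $f=\sum_{n\ge1}f_n\zeta^n$. With
$f=\frac32\log W$ it gives $\av{|W|^3}\le e^9$. Moreover,
\[
 \Bigl|\frac{d}{dt}\log|W|\Bigr|=\frac{|y'|}{P}\le\frac{|W|^3}{c^2}\le|W|^3 .
\]
The function $\log|W|$ has mean zero and so vanishes somewhere on the circle.
Therefore $\log(1+q)=\log W(1)\le2\pi e^9$.
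\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
By monotone convergence, at $\eps=\rho$ we have $K\le2$ and $q<\infty$, and the
equations $E_n=0$ still hold. Passing to the limit in~\eqref{eq:crest} shows
that $\delta=K-2h$ is positive there. It remains to prove exponential decay.

Fix $N\ge1$. For $\lambda\ge1$ put
\[
 \omega_n=\lambda^{\min(n,N)},\qquad
 Y(\lambda)=\sum_{n\ge1}\omega_na_n,\qquad
 S(\lambda)=\sum_{n\ge1}\omega_nb_n .
\]
These sums are finite, $Y(1)=h$, and $Y'\le S$. The weights satisfy
$\omega_n\le\omega_k\omega_{n-k}$ and $\omega_n\le\omega_{n+j}$. Multiplying
$E_n=0$ by $\omega_n$ and summing therefore gives
\[
 KS\le Y(1+S)+hS .
\]
As long as $Y\le h+\delta/2=K/2$, this implies $Y'\le S\le K/\delta$. Hence
$Y(\lambda)\le K/2$ at $\lambda=1+\delta^2/(2K)$. This value does not depend on
$N$, and letting $N\to\infty$ gives $\sum_na_n\lambda^n\le K/2$.
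\end{proof}

\subsection{The Branch Point}\label{sec:fold}

\begin{proof}[Proof of Proposition~\ref{prop:fold}]
By Proposition~\ref{prop:edge}, the results of Section~\ref{sec:linear} apply
with $\eps=\rho$. Put $s_*=\rho^2$, $G_*=G(s_*)$ and $M_*=M(s_*)$.

\emph{The spectral radius of $M_*$ is $1$.} If it were smaller, the implicit
function theorem would continue $G(s)$, and hence $K(s)$, analytically across
$s_*$. This contradicts Pringsheim's theorem. If it were larger, it would be an
isolated point of the spectrum. Then $M(s)$ would have a spectral value of
modulus greater than $1$ for $s<s_*$ close to $s_*$, contradicting
Lemma~\ref{lem:perron}(ii). Take $p$ and $\ell$ from
Lemma~\ref{lem:perron}(i), normalized by $\ell(p)=1$.

\emph{The other points of the circle.} Suppose that $|s|=s_*$ and $M(s)u=u$
with $u\ne0$, and write $|u|$ for the coordinatewise modulus. Since
$|M_{ik}(s)|\le M_{ik}(s_*)$, we have $|u|\le M_*|u|$. Applying $\ell$ shows
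that equality holds. Consequently no coordinate of $u$ vanishes, and
$|M_{11}(s)|=M_{11}(s_*)$. By~\eqref{eq:signs},
\[
 M_{11}(s)\succeq s\bigl(1+g_1(s)\bigr)\succeq s+\tfrac12s^2,
\]
so this equality forces $s=s_*$. For every other $s$ on the circle, $I-M(s)$ is
thus injective and, having index zero, invertible. The implicit function
theorem continues $G$ across such a point, and with it $K$, $c^2$ and the
$\alpha_n$.

\emph{The point $s_*$.} We have just seen that a non-zero element of
$\ker(I-M_*)$ has no vanishing coordinate. This kernel is therefore spanned by
$p$. Since the index is zero, $I-M_*$ maps $\ker\ell$ bijectively onto itself.
As $\ell(\partial_s\Psi)>0$, the map
\[
 (\dot s,\gamma)\longmapsto\dot s\,\partial_s\Psi-(I-M_*)\gamma
\]
is an isomorphism from $\mathbb C\times\ker\ell$ onto $\mA_r^0$. By the
implicit function theorem, the solutions of $G=\Psi(s,G)$ near $(s_*,G_*)$ form
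an analytic curve
\[
 s=s(\tau),\qquad G=G_*+\tau p+\gamma(\tau),\qquad\gamma(\tau)\in\ker\ell,
\]
which is real for real $\tau$. Differentiating the equation once gives
$s'(0)=0$ and $\gamma'(0)=0$. Differentiating again and applying $\ell$ gives
\[
 s''(0)=-\frac{\ell\bigl(D_G^2\Psi(p,p)\bigr)}{\ell(\partial_s\Psi)}<0,
\]
because $D_G^2\Psi(p,p)$ has non-negative coordinates, the first of which is at
least $s_*p_1^2$ by~\eqref{eq:signs}.

For $s$ near $s_*$ in the disk of convergence, $G(s)$ lies on this curve, with
$\tau=\ell(G(s)-G_*)$. This number is negative when $s<s_*$ is real. Hence
$\tau$ is a convergent power series in $\sqrt{1-s/s_*}$, with zero constant
term and negative linear coefficient.

By~\eqref{eq:Kc} and~\eqref{eq:signs}, each of $K$, $c^2$ and $\alpha_n$
($n\ge2$) is a function of $(s,G)$ with non-negative Taylor coefficients that
depends non-trivially on $g_1$. Its derivative along the curve at $\tau=0$ is
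its derivative in the direction $p$, which is positive. This proves the
assertion about square roots.

Finally, let $\tau$ be real and small, and put
$a_n=s(\tau)^{n/2}\alpha_n$. By Proposition~\ref{prop:key}
and~\eqref{eq:norms}, these numbers solve~\eqref{eq:LH} and decay
exponentially, uniformly in $\tau$. The conditions $c^2>0$ and $\Re W>0$
persist by continuity, so we have a curve of regular waves. Along it,
$a_1=s(\tau)^{1/2}$ has a non-degenerate maximum at $\tau=0$, while $c^2$ and
every $a_n$ with $n\ge2$ have positive derivatives there. The height
$2(a_1+a_3+\cdots)$ therefore has a positive derivative as well.
\end{proof}

\section{Further Remarks}

\begin{remark}
Levi-Civita works with $\log W$, whose real and imaginary parts give the
logarithm of the fluid speed and the angle of the surface, up to signs and a
constant. Equation~\eqref{eq:W} gives
\[
 \log W=-\log\Bigl(1-\frac{A}{1-G(A)}\Bigr),
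\]
so the expansion of $\log W$ in $\eps$ and $\zeta$ also has non-negative
coefficients.
\end{remark}

\begin{remark}
The proof characterizes $\rho$ as the first amplitude at which the positive
operator $M(\eps^2)$ has spectral radius $1$. We do not obtain $\rho$ or the
constants $C_f$ in closed form, and we have not tried to optimize the bounds
$1/5$ and $1/e$. The lower bound can be improved by any other region that is
invariant under the iteration of $\Psi$.
\end{remark}

\begin{remark}
Schwartz reports the same behaviour at every depth. Our proof covers infinite
depth only, because Proposition~\ref{prop:key} uses the specific form
of~\eqref{eq:E}. It also leaves open whether the expansion in powers of the
wave height, which Schwartz introduced in order to pass the branch point,
converges all the way to the highest wave.
\end{remark}

\end{document}
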